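\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cls}[1]{\mathsf{#1}}

\title{\bf Polylogarithmic-Seed Pseudorandom Generators for Multi-Pass Stack Machines and Read/Write Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A logspace machine with an unbounded stack has the power of polynomial time, and limiting its passes over a random tape gives a hierarchy of classes between $\cls P$ and $\cls{BPP}$. The best previous pseudorandom generator for these machines handles a constant number of passes with a seed of linear length. We construct an explicit generator that fools $k$ passes over $n$ bits with seed length $O(k^3\log^3 n)$. Consequently, the polylogarithmic levels of the hierarchy lie in deterministic quasi-polynomial time, and all subpolynomial levels lie in subexponential time. The same construction fools logspace algorithms with a fixed number of external read/write tapes and $r$ head reversals, with seed length $2^{O(r)}\log^3n$. For constant $r$ we obtain $O(\log^2n)$, the seed length of Nisan's generator. The results are unconditional. Any nontrivial polynomial-time generator against arbitrary polynomial numbers of passes, or against $O(\log n)$ reversals, would separate $\cls L$ from $\cls{NP}$.
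\end{abstract}

\section{Introduction}

Whether randomized polynomial time can be simulated efficiently without randomness is a central question of complexity theory. One way to measure partial progress is to restrict an algorithm's access to its random bits while leaving it all of its deterministic power. \citet{DPS09} and \citet{DNPS11} developed such a measure from the theorem of \citet{Cook71} that logspace machines with a stack decide exactly the languages in $\cls P$. Give the machine a random tape of polynomial length, allow it $k$ passes over that tape, and write $\cls{BPPdL}[k]$ for the resulting bounded-error class. One pass gives $\cls P$, and unrestricted access gives $\cls{BPP}$. To our knowledge, no subexponential-time derandomization was known even for two passes.

The standard tools against small-space computation are the generators of \citet{Nisan92} and \citet{INW94}. Their analyses meet three obstacles here. First, a stack can carry half of the random string to the other half, so the two halves are not separated by a short message. Second, successive passes can pair distant parts of the string in different ways. Third, the pairing depends on the random bits, so it is known neither to the generator nor in advance to the analysis.

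Lower bounds have been obtained in spite of these obstacles. \citet{DP10} proved a polynomial trade-off between the space and the number of passes of a stack machine. Generators have remained much weaker. The best previous one that we know of, due to \citet{BPW12}, fools a constant number of passes over $n$ bits with a seed of length linear in $n$.

We give a generator whose seed length is polynomial in the number of passes and in $\log n$. It expands a short label down a binary tree, as Nisan's generator does, but it uses hash functions of higher independence. The main work is in the analysis. We replace random blocks by pseudorandom ones in an order that depends on the computation. The order ensures that each block, when its turn comes, interacts with few blocks that have already been replaced. It then suffices for the block to balance a small family of tests, that is, to give them approximately their correct means.

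Our results are the following, stated for polynomial size and inverse-polynomial error.
\begin{itemize}
\item Stack machines with $k$ passes are fooled with seed length $O(k^3\log^3n)$. There is no restriction on running time or stack height, and the result extends to several heads (Theorem~\ref{thm:stack}).
\item The class $\cls{BPPdL}[k]$ lies in quasi-polynomial time for polylogarithmic $k$, and in subexponential time for subpolynomial $k$ (Theorem~\ref{thm:derand}).
\item Machines with a fixed number of read/write tapes and $r$ reversals are fooled with seed length $2^{O(r)}\log^3n$, and with seed length $O(\log^2n)$ when $r$ is constant (Theorem~\ref{thm:rw}).
\end{itemize}

Several neighboring models have been studied. \citet{GV20} treat oblivious read-$k$ branching programs whose reading order is known; see \citet{CHW26} for later work and other read-$k$ models. \citet{FK18} allow an unknown order for read-once programs. \citet{Yam16} obtains one bit of stretch against context-free languages with advice, and \citet{Vio19} obtains nearly quadratic stretch against Turing machines with one work tape. Our proofs use bounded-independence sampling \citep{BR94}, the separation of parse trees into parts with one hole \citep{Ruzzo80}, and the rule of always splitting the largest pile \citep{DS87,LO88}. Representing a stack machine by a nondeterministic device with unique witnesses is also a step in \citet{BPW12}.

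Section~\ref{sec:rw} concerns the read/write stream model of \citet{GS05}, in which an algorithm with little internal memory scans and rewrites several long tapes. Lower bounds are known for $o(\log n)$ reversals \citep{GHS06,BJR07,BH12}. They rest on the observation, which we also use, that one run brings together few combinations of input blocks. Our seed length is $n^{o(1)}$ throughout this range. We know of no earlier generator with subpolynomial seed for the model.

\section{Model Description}\label{sec:model}

Logarithms are to base two, $n\ge2$ is a power of two, and $0<\eps<1$. We write $U_n$ for a uniform string in $\bits^n$, and $G$ for the output of a generator on a uniform seed. The generator \emph{$\eps$-fools} $f:\bits^n\to\bits$ if $|\E f(G)-\E f(U_n)|\le\eps$. We identify a machine with the indicator of the strings $x\in\bits^n$ that it accepts.

Both models below are deterministic and halt on every $x$. Their transition tables are arbitrary. Thus $x$ plays the role of the random tape, while an algorithm's actual input and its internal memory are absorbed in the table and the control state. All heads start in the first cell, facing right, and stay on their tapes.

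\subsection{Stack Machines}

A \emph{stack machine of size $S$} has at most $S$ control states, an unbounded stack over at most $S$ symbols, and $h$ read-only heads on $x$. A \emph{pass} is a maximal period in which one head does not change direction. The machine makes $k$ passes if, on every $x$, its heads make at most $k$ passes in total. We assume $S\ge kn$. The machines of \citet{DPS09} have $h=1$ and polynomial size.

\subsection{Read/Write Streams}

A \emph{read/write machine of size $S\ge n$} has at most $S$ control states and $t$ tapes. Each tape has one head and $S$ cells, over an alphabet of at most $S$ symbols. The first $n$ cells of tape 1 initially hold $x$, and all other cells have arbitrary fixed contents. In a step, the machine reads and overwrites the scanned cells and then moves at most one head by one cell. It makes $r$ reversals if, on every $x$, its heads change direction at most $r$ times in total.

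The bound on tape length loses little. A Turing machine with $s$ bits of internal memory, $t$ external tapes and $r$ reversals uses at most $n2^{O((r+1)(t+s))}$ cells \citep{GS05,GHS06}. It is therefore covered with $\log S=O(\log n+(r+1)(t+s))$.

\section{Stack-Machine Case}\label{sec:stack}

\subsection{Grammar-Based Representation}

We first give each pass its own copy of the input. Consider Boolean variables $z_{i,m}$ indexed by the \emph{positions} $(i,m)\in[k]\times[n]$, and call $\{i\}\times[n]$ the $i$th \emph{track}. The \emph{boundary} of a set $I$ of positions is the number of adjacent pairs $(i,m),(i,m+1)$ with exactly one member in $I$.

For $w\ge1$, a \emph{$(k,w,M)$-grammar} has at most $k$ tracks and at most $M$ symbols. Each symbol $X$ has a \emph{scope} $I_X$, which is a set of positions with boundary at most $w$. The scope of the start symbol is the set of all positions. There are three kinds of rules:
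\begin{enumerate}[label=(\roman*)]
\item $X\to YZ$, where $I_X$ is the disjoint union of $I_Y$ and $I_Z$;
\item $X\to(z_p=c)$, where $I_X=\{p\}$ and $c\in\bits$;
\item $X\to\text{empty}$, where $I_X=\emptyset$.
\end{enumerate}
This is a fixed-length form of the multiple context-free grammars of \citet{SMFK91}. A finite parse tree rooted at $X$ prescribes an assignment on $I_X$. A parse tree rooted at the start symbol is \emph{complete}. The grammar is \emph{unambiguous} if different complete trees prescribe different assignments. It \emph{represents} $f$ if $f(x)=1$ exactly when some complete tree prescribes $z_{i,m}=x_m$ for all $i,m$. Unambiguity is required for all assignments, including those whose tracks differ.

\begin{proposition}\label{prop:stack}
A stack machine of size $S$ with $h$ heads and $k$ passes is represented by an unambiguous $(2k,2h,S^{O(h)})$-grammar.
\end{proposition}

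We need only one property of these grammars: they can be divided repeatedly so as to halve any chosen set of positions.

\begin{proposition}\label{prop:pieces}
Let an unambiguous $(k,w,M)$-grammar represent $f\not\equiv0$. There is a family of at most $2M^2$ \emph{pieces} with the following properties.
\begin{enumerate}[label=(\alph*)]
\item A piece $P$ has a scope $I_P$ with boundary at most $2w$, and a function $f_P:\bits^{I_P}\to\bits$ that is not identically zero.
\item There is a \emph{root piece}, with full scope, whose value is $f(x)$ when every track holds $x$.
\item For every piece $P$ and every $T\subseteq I_P$ with $|T|\ge2$, there is a finite expansion
\begin{equation}\label{eq:split}
f_P=\sum_{\alpha}\ \prod_{Q\in\mathcal Q_\alpha}f_Q .
\end{equation}
Each $\mathcal Q_\alpha$ is a list of at most five pieces whose scopes partition $I_P$, and each of these scopes contains at most $|T|/2$ positions of $T$.
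\end{enumerate}
\end{proposition}

\subsection{Proposed Generator}

The generator $G_{b,d}$ has two parameters: a label length $b\ge\log n$, which is a power of three, and an independence parameter $d$. Identify $\Omega=\bits^{2b}$ with the field $\mathbb F_2[X]/(X^{2b}+X^b+1)$. Take a complete binary tree with $n$ leaves, and number the nodes of each height by $b$-bit strings.

\medskip\noindent{\bf Seed.} Draw a uniform $b$-bit label for the root. Independently draw uniform polynomials $g_1,\dots,g_{\log n}$ of degree less than $d$ over $\Omega$.

\medskip\noindent{\bf Expansion.} If node $v$ at height $j$ has label $\sigma$, the two halves of $g_j(v,\sigma)$ are the labels of its children. Output the first bit of each leaf label, from left to right.

\medskip
The seed length is $b+2bd\log n$. Each output bit is computable from the seed in time polynomial in $b$ and $d$. The analysis uses only that the values of each $g_j$ are uniform and $d$-wise independent.

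\subsection{Theoretical Analysis}\label{sec:analysis}

We study one height $j$ at a time. Fix $g_1,\dots,g_{j-1}$, and put $g=g_j$ and $N=n/2^j$. The nodes at height $j$ divide the output into $N$ consecutive \emph{blocks}. Block $v$ is a fixed function of the pair $u_v\in\Omega$ of labels of the children of $v$. By placing the resulting string on every track, we regard $f$ and all $f_P$ as functions of $u\in\Omega^N$.

Let $\nu_v$ be the law of $g(v,\sigma)$ for fixed $g$ and uniform $\sigma$. For $A\subseteq[N]$, let $\mu_A$ be the product law with $u_v\sim\nu_v$ for $v\in A$ and $u_v$ uniform otherwise. We call the blocks in $A$ \emph{replaced}. Our task is to compare $\mu_\emptyset$ with $\mu_{[N]}$.

\subsubsection{Replacement Schedule}

A \emph{strip} is the set of positions of one block on one track. A piece \emph{touches} a block if its scope meets a strip of that block. It \emph{cuts} a strip if its scope meets the strip without containing it. When a block is replaced, we mark the first position of each of its strips. The \emph{load} of a piece is the number of marks in its scope.

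The schedule is a finite tree. Each of its nodes carries a set $A$ of replaced blocks and a list of pieces with disjoint scopes. At the root, $A=\emptyset$ and the list holds only the root piece. Each branch repeats the following round until $A=[N]$, with ties broken by a fixed rule.

\medskip\noindent{\bf Stage 1.} If the largest load is at least two, apply \eqref{eq:split} to a piece of largest load, with $T$ its set of marks. Create one child for each term, substituting $\mathcal Q_\alpha$ for that piece.

\medskip\noindent{\bf Stage 2.} Take all unreplaced blocks having a strip that is cut by a listed piece. If there are none, take the first unreplaced block. Replace these blocks one at a time. Replacing $v$ creates two children, both with $v$ added to $A$. In the \emph{keep} child the list is unchanged. In the \emph{drop} child all pieces touching $v$ are deleted.

\medskip
The drop children will account for the errors. Define
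\[
K=\lceil30wk(k+4)\log(13n)\rceil,\qquad W=n(2M^2+1)^{k+4}.
\]

\begin{proposition}\label{prop:schedule}
Whenever a block is about to be replaced, at most $k+4$ listed pieces touch it. Together these pieces touch at most $K$ previously replaced blocks.
\end{proposition}

These pieces may touch arbitrarily many unreplaced blocks. That causes no difficulty, because unreplaced blocks are independent of $g$.

For a node $\tau$ of the schedule, let $F_\tau$ be the product of the functions of its listed pieces. The next result limits the number of error terms that are nonzero at any one point. It is what allows the order of replacement to vary between branches.

\begin{proposition}\label{prop:leaves}
Let $\mathcal L_m$ be the set of leaves of the schedule reached through exactly $m$ drop children. For every $u\in\Omega^N$,
\[
\sum_{\tau\in\mathcal L_0}F_\tau(u)=f(u),\qquad \sum_{\tau\in\mathcal L_m}F_\tau(u)\le W^m\quad(m\ge1).
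\]
\end{proposition}

\subsubsection{Bias Analysis and Seed Length}

\begin{assumption}\label{ass:par}
The parameter $d$ is even, $d\ge24K+16$, and $2^{b/4}\ge\max\{d,2W\}$.
\end{assumption}

Put $\delta=2^{-b/4}$, and let $u[v\leftarrow\omega]$ be $u$ with coordinate $v$ set to $\omega$. Given $g$, call $u\in\Omega^N$ \emph{balanced} if
\begin{equation}\label{eq:balance}
\E_{\omega\text{ uniform}}\,\phi(u'[v\leftarrow\omega])\le\E_{\omega\sim\nu_v}\,\phi(u'[v\leftarrow\omega])+\delta
\end{equation}
for every block $v$, every product $\phi$ of at most $k+4$ piece functions, and every $u'$ that differs from $u$ in at most $K$ coordinates.

\begin{proposition}\label{prop:balance}
Under Assumption~\ref{ass:par}, each fixed $u$ is balanced with probability at least $1-2^{-b}$ over $g$.
\end{proposition}

Propositions~\ref{prop:schedule}--\ref{prop:balance} give a one-sided bound on the bias of the generator.

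\begin{theorem}\label{thm:grammar}
Let $f$ be represented by an unambiguous $(k,w,M)$-grammar. Under Assumption~\ref{ass:par},
\[
\E f(G_{b,d})\ge\E f(U_n)-3W2^{-b/4}\log n .
\]
\end{theorem}

For a deterministic machine, the bound applies to both acceptance and rejection. This gives our main result.

\begin{theorem}\label{thm:stack}
For all $n,S,h,k,\eps$, there are explicit parameters $b,d$ for which $G_{b,d}$ $\eps$-fools every stack machine of size $S$ with $h$ heads and $k$ passes. The seed length is
\[
O\big(h^2k^3\log^2n\,\log(S/\eps)\big).
\]
\end{theorem}

\section{Read/Write-Stream Case}\label{sec:rw}

\subsection{Automaton-Based Representation}

We remove writing by regenerating the contents of a tape whenever they are needed. A \emph{$k$-track automaton} is a finite directed multigraph with an initial and a final state. An edge may test that one variable $z_{i,m}$ has a specified value, and it may print one symbol. An \emph{accepting path} is any finite walk from the initial to the final state. Each track has a direction, and every accepting path must test all variables of the track, once each, in that direction. The automaton is \emph{unambiguous} if each assignment is consistent with at most one accepting path. It \emph{represents} $f$ if $f(x)=1$ exactly when some accepting path is consistent with $x$ on every track.

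The \emph{pattern} of a run is the sequence $\alpha=(a_1,\dots,a_\rho)$ of tapes on which its reversals occur. There are at most $(t+1)^r$ patterns. Let $f_\alpha$ indicate acceptance with pattern $\alpha$.

\begin{proposition}\label{prop:rw}
For a read/write machine of size $S$ with $t$ tapes and $r$ reversals, each $f_\alpha$ is represented by an unambiguous automaton with at most $2^r$ tracks and $S^{O(2^r(t+r))}$ states. It is also represented by an unambiguous $(2^r,2^r,S^{O(2^r(t+r))})$-grammar.
\end{proposition}

\subsection{Bias Analysis and Seed Length}

Theorem~\ref{thm:grammar} now applies. For a constant number of tracks we can also save a factor of $\log n$. Fixing one block removes a track from every part of the path that reads the block. This permits an induction by repeated use of the Cauchy--Schwarz inequality, in the spirit of \citet{BNS92} and \citet{Vio09}.

\begin{proposition}\label{prop:constant}
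For every $k$ there is a constant $C_k$ with the following property. If $M\ge n$ and $b\ge C_k\log(M/\eps)$, then $G_{b,2k}$ $\eps$-fools every function represented by an unambiguous automaton with at most $k$ tracks and $M$ states.
\end{proposition}

\begin{theorem}\label{thm:rw}
With suitable explicit parameters, $G_{b,d}$ $\eps$-fools every read/write machine of size $S$ with $t$ tapes and $r$ reversals, using seed length
\begin{enumerate}[label=(\alph*)]
\item $O\big(64^r\log^2n\,(t\log S+\log(1/\eps))\big)$ for arbitrary $r$ and $t$;
\item $O\big(\log n\,\log(S/\eps)\big)$ for fixed $r$ and $t$.
\end{enumerate}
\end{theorem}

The model contains ordinary read-once branching programs, so an improvement of part (b) would improve on Nisan's generator.

\section{Application: Derandomizing the Pass Hierarchy}

Let $\ell$ denote the input length. A language belongs to $\cls{BPPdL}[k]$ if it is decided with error at most $1/3$ by a halting machine with $O(\log\ell)$ work space, a stack, unrestricted read-only access to its input, and at most $k(\ell)$ passes over a read-only random tape of polynomial length.

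\begin{theorem}\label{thm:derand}
If $k(\ell)$ is polynomially bounded and computable in time $\ell^{O(1)}$, then
\[
\cls{BPPdL}[k]\subseteq\cls{DTIME}\big(2^{O(k^3\log^3\ell)}\big).
\]
In particular, polylogarithmically many passes can be simulated in quasi-polynomial time, and $\cls{BPPdL}[\ell^{o(1)}]\subseteq\bigcap_{\gamma>0}\cls{DTIME}(2^{\ell^\gamma})$.
\end{theorem}

\begin{remark}
For polynomial size and inverse-polynomial error, our seed length is $n^{o(1)}$ with $n^{o(1)}$ passes, or with $o(\log n)$ reversals on a fixed number of tapes. Both ranges end at a barrier. Every language in $\cls L$ can be decided with polynomially many passes, and also with $O(\log n)$ reversals \citep{CY91}. The range of a polynomial-time generator with seed length at most $n-2$ is a language in $\cls{NP}$ of density at most $1/4$. If the generator $1/2$-fooled all polynomial-size machines of either kind, that language would lie outside $\cls L$.
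\end{remark}

\section{Conclusion}

A stack or a read/write tape can move a large amount of information, but with few passes it can bring together only few parts of the random string. By choosing the order of a hybrid argument separately on each branch of the computation, we turned this limitation into a generator with polylogarithmic seed. The resulting simulation takes quasi-polynomial time even for two passes, and we leave open whether $\cls{BPPdL}[2]=\cls P$. We also leave open whether seed length $O(\log^2n)$ suffices for stack machines with a constant number of passes.

\appendix
\section{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:stack}]
We build a deterministic simulator with a stack and $2k$ tracks. Half of the tracks are read from left to right and half from right to left. When a head starts a pass, the simulator finishes reading the track previously used by that head, if any. It then takes the next unused track of the required direction, reads it up to the head's position, and uses it for the pass. It rejects if the machine rejects or exceeds its allowed passes or tape bounds. If the machine accepts, the simulator finishes the open tracks, reads the unused ones in turn, empties the stack, and enters a halting state $q_F$.

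At most $h$ tracks are partly read at any time. Besides the control state, the simulator stores $O(h)$ counters, the scanned bits and $O(1)$ stack symbols. It therefore has $S^{O(h)}$ states. Each state $q$ determines the set $J_q$ of positions already read, and $J_q$ has boundary at most $h$.

By subdividing steps, we arrange that each non-halting state reads a specified position, pushes a specified symbol, or pops. An internal step is a push followed by a pop. The simulator starts in a state $q_0$ with an empty stack, pushes a bottom marker first, and removes it last.

For $J_p\subseteq J_q$, introduce a symbol $[p,q]$ with scope $J_q\setminus J_p$. Its boundary is at most $2h$. For each position $e$ and bit $c$, introduce a symbol $L_{e,c}$ with the single rule $L_{e,c}\to(z_e=c)$. Add the following rules whenever their symbols exist:
\begin{itemize}
\item $[q,q]\to\text{empty}$;
\item $[p,q]\to L_{e,c}\,[p',q]$, if $p$ reads $e$ and moves to $p'$ on seeing $c$;
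\item $[p,q]\to[p',s]\,[s',q]$, if $p$ pushes a symbol $\gamma$ and moves to $p'$, and $s$ is a popping state that moves to $s'$ on $\gamma$.
\end{itemize}
A run that starts and ends with an empty stack is empty, begins with a read, or begins with a push that has a unique matching pop. By induction, parse trees rooted at $[p,q]$ correspond bijectively to such runs from $p$ to $q$. Take $[q_0,q_F]$ as the start symbol. The simulator is deterministic and $q_F$ is halting, so each assignment has at most one complete tree. When all tracks hold $x$, it has one exactly if the machine accepts $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pieces}]
Delete the symbols that occur in no complete tree. For each remaining $X$, define a piece $[X]$ with scope $I_X$. Its function counts the parse trees rooted at $X$ that prescribe a given assignment. For $\emptyset\ne I_Y\subseteq I_X$, define a piece $[X/Y]$ with scope $I_X\setminus I_Y$. Its function counts, in the same way, the trees rooted at $X$ with one unexpanded leaf labeled $Y$, called the hole. The hole may be the root when $X=Y$. There are at most $M+M^2$ pieces, and their boundaries are at most $2w$.

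These counts are at most one. For $[X]$, complete two trees with the same assignment by the same fixed tree above $X$. Unambiguity forces them to be equal. For $[X/Y]$, also fill both holes with the same fixed tree rooted at $Y$. The complete trees again coincide, so it remains to check that the holes are at the same node. Two distinct nodes with identical finite subtrees cannot be nested. They would thus have disjoint scopes, which is impossible because $I_Y\neq\emptyset$.

Discard the pieces that are identically zero, and omit all terms containing them below. This proves (a), and the start symbol gives (b).

For (c), call a node or symbol \emph{heavy} if its scope contains more than $|T|/2$ positions of $T$. A heavy scope contains at least two positions. In a tree for $[X]$, the heavy nodes form a path from the root. The last one uses a rule $Z\to Z_1Z_2$ with neither child heavy. Cutting there gives trees for $[X/Z]$, $[Z_1]$ and $[Z_2]$, whose scopes each contain at most $|T|/2$ positions of $T$. Conversely, three such trees assemble into a tree whose last heavy node is the joining node. Summing over these rules gives \eqref{eq:split}.

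In a tree for $[X/Y]$, the root is heavy and the hole is not. Take the last heavy node $Z$ on the path to the hole. Let $Z'$ be its child on that path and $Z''$ its other child. Cutting there gives $[X/Z]$, $[Z'/Y]$ and $[Z'']$. This is again a bijection when we sum over the rule and the choice of child. The first two scopes contain at most $|T|/2$ positions of $T$. If the third contains more, apply the preceding case to $[Z'']$ and $T\cap I_{Z''}$. At most five pieces result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schedule}]
At the start of a round, no listed piece cuts a strip of an unreplaced block. This holds initially and is restored by Stage 2. Since scopes are disjoint, an unreplaced block is then touched by at most $k$ pieces. Stage 1 raises this number by at most four, and Stage 2 does not raise it. This proves the first claim.

A piece cuts at most $2w$ strips, because each cut strip contains a pair counted in its boundary. Only the five or fewer new pieces can cut strips of unreplaced blocks. A round therefore replaces at most $10w$ blocks and adds at most $a=10wk$ marks.

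Put $\lambda=2^{1/(2a)}$, and consider $\Phi=\sum_P\lambda^{\mathrm{load}(P)}$, summed over the list. Suppose a round starts with a nonempty list whose largest load is $m$, and put $x=\lambda^m$. Stage 1 changes $\Phi$ by at most $5\sqrt x-x$. This also holds when nothing is split, since then $x\le\lambda<25$. All loads remain at most $m$ after Stage 1. If piece $P$ receives $a_P$ marks in Stage 2, then $\sum_Pa_P\le a$. Deletions only decrease $\Phi$, so Stage 2 increases it by at most
\[
x\sum_P(\lambda^{a_P}-1)\le x(\lambda^a-1)\le x/2 .
\]
The total increase is at most $5\sqrt x-x/2<13$. Initially $\Phi=1$, and there are at most $N\le n$ rounds. Hence $\Phi\le13n$ at the start of every round, and loads never exceed $2a\log(13n)+a$.

If a piece touches a replaced block, it contains a mark of that block or cuts one of its strips. It therefore touches at most $2a\log(13n)+a+2w\le3a\log(13n)$ replaced blocks. Multiplying by $k+4$ gives the second claim.
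\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:leaves}]
The first identity follows by repeated use of \eqref{eq:split}.

Define the \emph{record} of a leaf as the sequence that lists, for each drop on its branch, the replaced block and the set of deleted pieces. By Proposition~\ref{prop:schedule}, the leaves in $\mathcal L_m$ have at most $W^m$ records. It suffices to show that each record belongs to at most one leaf $\tau$ with $F_\tau(u)=1$.

Fix a satisfying assignment for every piece. Let $z$ be the assignment to the tracks determined by $u$. Obtain $z'$ from $z$ by overwriting the scope of each deleted piece with its satisfying assignment. These scopes are pairwise disjoint, so $z'$ is well defined. It depends only on $u$ and the record, and its tracks need not agree.

Suppose $F_\tau(u)=1$. The deleted scopes are disjoint from those listed at $\tau$, so all deleted pieces and all pieces at $\tau$ have value one at $z'$. Moving upward and using \eqref{eq:split}, every piece listed at every ancestor of $\tau$ has value one at $z'$.

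Now follow the branch downward. At a split, the terms of \eqref{eq:split} are nonnegative integers with sum one at $z'$. Thus $z'$ determines the child. At a replacement, the record determines the child. Hence $u$ and the record determine $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balance}]
Fix $v$, $\phi$ and $u'$. The mean under $\nu_v$ in \eqref{eq:balance} is an average of $2^b$ variables in $[0,1]$. They are $d$-wise independent, and each has expectation equal to the left side. The $d$th moment of their centered sum is the same as under full independence. A centered variable in $[-1,1]$ is dominated in convex order by a uniform sign, so this moment is at most $(d-1)!!\,2^{bd/2}\le(d2^b)^{d/2}$. By Markov's inequality, \eqref{eq:balance} fails with probability at most
\[
\Big(\frac{d}{\delta^22^b}\Big)^{d/2}\le2^{-bd/8}\le2^{-b(3K+2)} .
\]
There are at most $W\le2^b$ pairs $(v,\phi)$ and at most $(N2^{2b})^K\le2^{3bK}$ points $u'$. A union bound completes the proof.
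\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rw}]
Fix $\alpha=(a_1,\dots,a_\rho)$. Let $y_0$ be the initial contents of tape 1, listed from left to right. If the run has at least $j$ reversals and the first $j$ follow $\alpha$, let $y_j$ be the contents of tape $a_j$ at reversal $j$. We take the contents after the write and before the move, and list them in the head's new direction. That direction is determined by $\alpha$.

\smallskip\noindent\emph{One-way simulation.} From reversal $i$ until the next reversal on tape $a_i$, each cell entered on that tape holds its symbol from $y_i$. The run up to reversal $j$ can therefore be simulated by a deterministic finite-state device $B_j$ that reads $y_0,\dots,y_{j-1}$ once each, in order within each string. At reversal $i<j$, it advances in $y_i$ to the head's position. The fixed initial contents of the other tapes are built into $B_j$.

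We make $B_j$ print the reverse of $y_j$. Consider the pass on tape $a_j$ that ends at reversal $j$. At its start, $B_j$ prints the symbols that it skips before the head's cell. During the pass, it prints the contents of each cell as the head leaves it. At reversal $j$, it prints the scanned symbol and the unread remainder of the string for that pass. It then reads its other inputs to the end and accepts. It rejects if the run departs from $\alpha$ or halts earlier.

Define $B_{\rho+1}$ similarly, except that it prints nothing and accepts exactly when the machine accepts with pattern $\alpha$. Each $B_j$ stores a control state, $t$ scanned symbols and $O(t+r)$ counters, so it has $S^{O(t+r)}$ states. We may assume that a step reads at most one symbol, from an input specified by the state, and prints at most one symbol.

\smallskip\noindent\emph{Composition.} We construct unambiguous automata $\mathcal A_0,\dots,\mathcal A_\rho$ with the following property. When all tracks hold $x$, $\mathcal A_j$ has a consistent accepting path exactly if $y_j$ is defined, and that path prints $y_j$. For $\mathcal A_0$, one track and $S+1$ states suffice.

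Given $\mathcal A_0,\dots,\mathcal A_{j-1}$, put them on disjoint sets of tracks and form their product with $B_j$. If $B_j$ needs no input, it takes its step. If it needs input $i$, the product follows an edge of $\mathcal A_i$ and inherits its test. If that edge prints a symbol, $B_j$ consumes the symbol and takes its step. Once $B_j$ accepts, the automata $\mathcal A_0,\dots,\mathcal A_{j-1}$ proceed in turn to their final states along edges that print nothing. The product prints only what $B_j$ prints.

Because $B_j$ is deterministic, the component paths determine their interleaving. Accepting paths of the product thus correspond bijectively to tuples of accepting paths whose printed strings $B_j$ reads completely and accepts. The product is therefore an unambiguous automaton. For $j\le\rho$, obtain $\mathcal A_j$ by reversing its edges and exchanging its initial and final states. This preserves unambiguity and reverses both the printed string and the track directions. For $j=\rho+1$, the product itself is an automaton $\mathcal A_{\rho+1}$ representing $f_\alpha$.

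The track counts satisfy $k_0=1$ and $k_j=\sum_{i<j}k_i$, so $k_{\rho+1}=2^\rho$. The state counts satisfy $\log|\mathcal A_j|\le O((t+r)\log S)+\sum_{i<j}\log|\mathcal A_i|$, which gives the stated size.

\smallskip\noindent\emph{Grammar.} Delete the states that lie on no accepting path; if none remain, the claim is trivial. All paths from the initial state to $q$ test the same set $J_q$ of variables, since they have a common completion. On each track, $J_q$ is a prefix or a suffix. Use $q$ as a symbol whose scope is the complement of $J_q$, which has boundary at most $2^r$. For an edge from $q$ to $q'$, add $q\to L\,q'$, where $L$ derives the edge's test, or derives empty if there is no test. Let the final state derive empty, and start from the initial state. Complete trees correspond to accepting paths, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
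Delete useless states and define $J_q$ as in the preceding proof. The number of paths from $p$ to $q$ consistent with an assignment is zero or one, by unambiguity. It depends only on $J_q\setminus J_p$, which is an interval on each track. An edge with a test is determined by its endpoints and the tested value, so there are at most $2M^2$ such edges.

Fix a height and use the notation of Section~\ref{sec:analysis}. An \emph{$i$-segment} is a function of $u$ obtained from one of these path counts by placing the string determined by $u$ on at most $i$ \emph{active} tracks, and arbitrary constants on the others. Let
\[
e(i,m)=\sup\big|\E_g\E_{\mu_A}F-\E_{\mu_\emptyset}F\big| .
\]
Here $F$ ranges over products of at most $m$ $i$-segments and $A$ over subsets of $[N]$. The law of $g$ ranges over all those whose values on $A\times\bits^b$ are $2i$-wise uniform, meaning that any $2i$ or fewer are independent and uniform. Clearly $e(0,m)=0$. We claim that, for $i\ge1$,
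\begin{equation}\label{eq:recursion}
e(i,m)\le n(2M^2)^{2im}\sqrt{2^{-b}+4e(i-1,\,2(2i+1)m)} .
\end{equation}

Replace the blocks of $A$ one at a time, and consider the step from $\mu_{A'}$ to $\mu_{A'\cup\{v\}}$. Group the paths of each segment by the sequence of edges that test the first or last position of a strip of $v$ on an active track. There are at most $2i$ such edges. This writes the segment as a sum of at most $(2M^2)^{2i}$ terms. Each term is a product of tests of bits of $v$ and at most $2i+1$ shorter segments. On each active track, the interval of a shorter segment avoids both ends of the strip. It is thus inside the strip or disjoint from it.

Consequently $F$ is a sum of at most $(2M^2)^{2im}$ terms $\phi R$. The factor $\phi$ collects the tests of bits of $v$ and the shorter segments that meet $v$ on an active track. The factor $R$ takes values in $\bits$ and does not depend on $u_v$. Fixing $u_v=\omega$ makes at least one active track constant in every segment of $\phi$. Thus $\phi_\omega(u)=\phi(u[v\leftarrow\omega])$ is zero or a product of at most $(2i+1)m$ $(i-1)$-segments.

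Let $\bar\phi=\E_\omega\phi_\omega$ for uniform $\omega$, and let $\Delta=\E_\sigma\phi_{g(v,\sigma)}-\bar\phi$. The term $\phi R$ contributes at most $(\E_g\E_{\mu_{A'}}\Delta^2)^{1/2}$ to the error of this step. Expand
\[
\Delta^2=\E_{\sigma,\sigma'}\,(\phi_{g(v,\sigma)}-\bar\phi)(\phi_{g(v,\sigma')}-\bar\phi).
\]
The pairs with $\sigma=\sigma'$ contribute at most $2^{-b}$. For $\sigma\ne\sigma'$, condition on $g(v,\sigma)$ and $g(v,\sigma')$. The values of $g$ on $A'\times\bits^b$ remain $(2i-2)$-wise uniform. Multiplying out the two factors gives four averages of products of at most $2(2i+1)m$ $(i-1)$-segments. We may therefore change $\mu_{A'}$ to $\mu_\emptyset$ at a cost of $4e(i-1,2(2i+1)m)$. After this change, $u$ is independent of the two conditioned values, which are independent and uniform. Averaging over them gives zero. This proves \eqref{eq:recursion}.

Iterating gives $e(k,1)\le M^{c_k}2^{-b/2^k}$ for a constant $c_k$. Let $H_j$ be the output obtained by giving the nodes at height $j$ independent uniform labels and expanding with $g_j,\dots,g_1$. Then $H_0=U_n$ and $H_{\log n}=G_{b,2k}$ in law. Given $g_1,\dots,g_j$, the strings $H_{j-1}$ and $H_j$ arise from $\mu_\emptyset$ and $\mu_{[N]}$, respectively. The total error is at most $M^{c_k}2^{-b/2^k}\log n$, which is at most $\eps$ for large enough $C_k$.
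\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grammar}]
We may assume $f\not\equiv0$. Fix a height, the lower polynomials, and $g$. Let $\chi_A(u)=1$ if some balanced point agrees with $u$ outside $A$, and let $\chi_A(u)=0$ otherwise. For a node $\tau$ of the schedule with replaced set $A$, define
\[
\Psi(\tau)=\E_{\mu_A}[\chi_AF_\tau].
\]
At a split, $\Psi(\tau)$ is the sum of its values at the children, by \eqref{eq:split}.

Suppose that $\tau$ replaces $v$. Write $F_\tau=\phi R$, where $\phi$ is the product of the pieces touching $v$. We have $\chi_A\le\chi_{A\cup\{v\}}$, and neither $\chi_{A\cup\{v\}}$ nor $R$ depends on $u_v$. Fix the other coordinates so that $\chi_{A\cup\{v\}}(u)=1$, and choose a balanced $u^*$ agreeing with $u$ outside $A\cup\{v\}$. Obtain $u'$ from $u^*$ by copying from $u$ the coordinates in $A$ touched by $\phi$. Then
\[
\phi(u[v\leftarrow\omega])=\phi(u'[v\leftarrow\omega])\qquad\text{for all }\omega .
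\]
By Proposition~\ref{prop:schedule}, $\phi$ has at most $k+4$ factors, and $u'$ differs from $u^*$ in at most $K$ coordinates. Hence \eqref{eq:balance} applies. Multiplying it by $\chi_{A\cup\{v\}}R\ge0$ and averaging over the other coordinates gives
\[
\Psi(\tau)\le\Psi(\tau_{\rm keep})+\delta\,\Psi(\tau_{\rm drop}).
\]

Every leaf has $A=[N]$. Iterating from the root, and using Proposition~\ref{prop:leaves} and $\delta W\le1/2$, we obtain
\[
\E_{\mu_\emptyset}f-\Pr_{\mu_\emptyset}[u\text{ is not balanced}]
\le\Psi(\text{root})
\le\E_{\mu_{[N]}}\sum_{m\ge0}\delta^m\sum_{\tau\in\mathcal L_m}F_\tau
\le\E_{\mu_{[N]}}f+2\delta W .
\]
The law $\mu_\emptyset$ does not depend on $g$. Averaging over $g$ and applying Proposition~\ref{prop:balance} therefore gives
\[
\E_g\E_{\mu_{[N]}}f\ge\E_{\mu_\emptyset}f-2^{-b}-2\delta W\ge\E_{\mu_\emptyset}f-3\delta W .
\]
For the hybrids $H_j$ defined in the preceding proof, this says $\E f(H_j)\ge\E f(H_{j-1})-3\delta W$. Sum over the $\log n$ heights.
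\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
Apply Proposition~\ref{prop:stack} to the machine and to the machine with acceptance and rejection exchanged. For both grammars we may take $K=O(hk^2\log n)$ and $\log W=O(hk\log S)$. Choose $d=24K+16$, and let $b$ be the least power of three with
\begin{equation}\label{eq:choice}
2^{b/4}\ge3dW(\log n)/\eps .
\end{equation}
Assumption~\ref{ass:par} holds. Theorem~\ref{thm:grammar}, applied to $f$ and $1-f$, gives $|\E f(G_{b,d})-\E f(U_n)|\le\eps$. Since $b=O(hk\log S+\log(1/\eps))$, the seed length $b+2bd\log n$ is as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rw}]
Write $f=\sum_\alpha f_\alpha$ and put $\eps'=\eps/(t+1)^r$.

For (a), use the grammars of Proposition~\ref{prop:rw}. They have $K=O(8^r\log n)$ and $\log W=O(4^r(t+r)\log S)=O(8^rt\log S)$. Take $d=24K+16$, and choose $b$ by \eqref{eq:choice} with $\eps'$ in place of $\eps$. Then $b=O(8^rt\log S+\log(1/\eps))$, which gives the stated seed length. Summing Theorem~\ref{thm:grammar} over the patterns gives $\E f(G_{b,d})\ge\E f(U_n)-\eps$. The same argument for $1-f$ gives the other inequality.

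For (b), the automata of Proposition~\ref{prop:rw} have a constant number of tracks and $S^{O(1)}$ states. Apply Proposition~\ref{prop:constant} with error $\eps'$ and sum over the patterns. Here $d=O(1)$ and $b=O(\log(S/\eps))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derand}]
Fix an input of length $\ell$, and pad the random tape to a power of two. As a function of that tape, the algorithm is a stack machine of size $\ell^{O(1)}$ with one head and $k$ passes. Theorem~\ref{thm:stack} with $\eps=1/10$ gives a generator with seed length $O(k^3\log^3\ell)$, and the algorithm is correct on a majority of its seeds. For each seed, the outcome is that of a deterministic logspace stack machine on the input and the generated string. It can be computed in polynomial time by the theorem of \citet{Cook71}. Enumerating the seeds proves the inclusion. For $\ell^{o(1)}$ passes, apply it with $k=\lceil\ell^{\gamma/4}\rceil$ for each rational $\gamma>0$.
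\end{proof}

\end{document}
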